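\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{openq}[thm]{Open Question}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}

\title{Closed hyperbolic $3$-manifolds with\\ finitely generated positive cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper constructs infinitely many closed hyperbolic $3$-manifolds whose fundamental groups have a positive cone that is finitely generated as a semigroup, and hence an isolated left-order. The manifolds are non-orientable surface bundles over the circle, and every even fibre genus occurs. Their orientable covers have regular positive cones. This answers a question of Antol\'in, Rivas and Su about hyperbolic groups. It also shows that the geodesic hypotheses in the non-existence results of Calegari and of Su cannot be removed. The orders are obtained by bending an action of a surface group on the line at infinitely many heights.

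\medskip
\noindent\textbf{Keywords:} Left-orderable groups, finitely generated positive cones, regular positive cones, isolated orders, hyperbolic $3$-manifolds.
\end{abstract}

\setcounter{section}{-1}
\section{Overview}

\subsection{Problem summary}

A \emph{positive cone} of a group $G$ is a subsemigroup $P$ such that
$$G = P \sqcup \{1\} \sqcup P\inv.$$
It carries the same information as the left-order defined by $g \prec h \iff g\inv h \in P$. The cone is \emph{regular} if it is the image of a regular language over a finite generating set of $G$. It is \emph{finitely generated} if $P = \langle X \rangle^+$ for a finite set $X$. The second condition is much the stronger one. It implies regularity, and it makes $\prec$ an isolated point of the space of left-orders \cite[Section 2.2.3]{DNR}.

A recurring theme in the study of such cones, and in particular of Su's thesis \cite{Su25}, is that negative curvature works against them. In 2022, Antol\'in, Rivas and Su \cite{ARS} asked whether any non-elementary hyperbolic group has a regular positive cone. The question goes back to Calegari \cite{Cal}, who considered it for hyperbolic $3$-manifold groups and languages of geodesics. We show that a closed hyperbolic $3$-manifold group can even have a finitely generated positive cone.

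\subsection{Main results}

In Section \ref{sec: surface} we define, for each $m \geq 1$, an explicit orientation-reversing pseudo-Anosov map $f_m$ of the closed orientable surface of genus two. Let $M_m$ be its mapping torus. It is a closed non-orientable hyperbolic $3$-manifold.

\begin{thm}[See Sections \ref{sec: fg} and \ref{sec: many}]\label{thm: main}
For every $m \geq 1$, the group $\pi_1(M_m)$ has infinitely many finitely generated positive cones, no two of which are related by an automorphism. In particular, it has infinitely many isolated left-orders.
\end{thm}

\begin{thm}[See Section \ref{sec: covers}]\label{thm: genus}
For every even $g \geq 2$, there are infinitely many closed hyperbolic $3$-manifolds which fibre over the circle with orientable fibre of genus $g$, and whose fundamental groups have a finitely generated positive cone.
\end{thm}

\begin{cor}[See Section \ref{sec: covers}]\label{cor: regular}
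The fundamental group of every finite cover of $M_m$ has a regular positive cone. In particular, there are closed orientable hyperbolic $3$-manifolds whose groups have regular positive cones.
\end{cor}

Earlier results on hyperbolic groups are all negative. In 2003, Calegari \cite{Cal} sketched a proof that no finite state automaton recognises the positive geodesics of a hyperbolic $3$-manifold group. In 2017, Hermiller and \v{S}uni\'c \cite{HS} showed that free products have no regular positive cones. A 2020 result of Su \cite{Su20} excludes regular quasi-geodesic positive cone languages in all acylindrically hyperbolic groups. A 2022 result of Alonso, Antol\'in, Brum and Rivas \cite{AABR} excludes regular cones in non-abelian limit groups, such as the groups of closed orientable hyperbolic surfaces. Corollary \ref{cor: regular} shows that the results of Calegari and Su fail without their hypotheses on the words.

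Finitely generated positive cones were found on braid groups by Dubrovina and Dubrovin in 2001 \cite{DD}, and on torus knot groups and related amalgams by Navas \cite{Nav}, Dehornoy \cite{Deh} and Ito \cite{Ito16}. The group $F_n \times \bZ$, with $n \geq 2$, has one exactly when $n$ is even \cite{MMRT, Su25, Su26}. We know of no earlier example in the literature of a non-elementary hyperbolic group with a regular positive cone or an isolated left-order.

\subsection{Motivation}

Write $\pi_1(M_m) = K \rtimes \langle t \rangle$, where $K$ is the group of the fibre. The obvious left-orders are lexicographic, with $\langle t \rangle$ leading. None of them is regular, because it would restrict to a regular order on $K$ \cite{ARS}, which is impossible by \cite{AABR}. We therefore look for an action on an ordered set in which the orbits of $K$ are unbounded and $t$ is a long translation.

We start with an action of the mapping torus group $\Gamma$ of a reflection. The effect of a Dehn twist on this action can be switched on above a given height, by a map which is piecewise in $\Gamma$. Doing this at every multiple of a large height $N$ replaces the reflection by a pseudo-Anosov map. Two things then need proof. The first is that infinitely many modifications converge. They do, because elements of $K$ represented by straight lines in a flat metric move points by a bounded amount. The second is that the new order is finitely generated. It is, because our criterion for finite generation is local, and the old and new actions are locally the same.

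\subsection{Structure of the paper}

\begin{itemize}
\item Section \ref{sec: chains} contains the criterion for finite generation, which is in the spirit of the Markov maps of Bowen and Series \cite{BS}. It also defines bending, an order-theoretic analogue of the surgeries of Goodman \cite{Goo} and Fried \cite{Fri} on Anosov flows.
\item Section \ref{sec: surface} defines the manifolds.
\item Section \ref{sec: base} builds the action of $\Gamma$. It begins with a lifted Schottky action, as in the work of Mann and Rivas on $F_2 \times \bZ$ \cite{MR}. It then places two copies of that action in each other's gaps, an idea used for amalgams by Ito \cite{Ito16, Ito17} and, on the circle, by Kova\v{c}evi\'c \cite{Kov} and Carnevale \cite{Car}.
\item Section \ref{sec: bend} bends this action infinitely often and proves finite generation.
\item Section \ref{sec: applications} completes the proofs of the main results. The passage to covers adapts Su's use of the powers of the least positive element as a transversal \cite{Su20, Su26}.
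\end{itemize}

\section{Groups acting on ordered sets}\label{sec: chains}

In this section, we set up three general tools. The actions we construct have several orbits, so we work with ordered sets rather than ordered groups.

\subsection{Finitely generated chains}

\begin{defn}[Chain and cut]
A \emph{$G$-chain} is a totally ordered set $\Omega$ on which $G$ acts by order-preserving bijections. A \emph{cut} $x$ is a partition of $\Omega$ into a non-empty lower set and a non-empty upper set, with every point of the first less than every point of the second. We write $u < x < v$ if $u$ is in the lower set and $v$ is in the upper set, and call $[u,v]$ a \emph{neighbourhood} of $x$.

A statement holds \emph{near} $x$ if it holds on some neighbourhood. It holds \emph{just below} (resp. \emph{just above}) $x$ if it holds on the lower (resp. upper) part of some neighbourhood.
\end{defn}

The image of a cut $x$ under an order-preserving bijection is determined by the values of the bijection just below $x$, and also by its values just above $x$.

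\begin{defn}[Finitely generated chain]
A $G$-chain is \emph{finitely generated} if there is a finite set $E$ of increasing pairs of points such that any $w < w'$ are joined by a sequence $w = w_0 < \dots < w_r = w'$ with every $(w_i, w_{i+1})$ in $GE$.
\end{defn}

\begin{lem}[Rounding]\label{lem: round}
Let $G$ act freely on a finitely generated chain $\Omega$. Let $y \in \Omega$, and let $H \leq G$ have finite index. Suppose that for every $w \in \Omega$, the orbit $Hy$ has a least point $\lceil w \rceil$ that is $\geq w$. Then $P = \{h \in H \mid hy > y\}$ is a finitely generated positive cone of $H$.
\end{lem}

\begin{proof}
The set $P$ is a positive cone because the action is free. After adding finitely many translates to $E$, we may assume that $GE = HE$. Write $\lceil w \rceil = h_w y$. The map $w \mapsto \lceil w \rceil$ is non-decreasing and $H$-equivariant. Hence the elements $h_u\inv h_v$ with $(u,v) \in HE$ form a finite subset of $P \cup \{1\}$. Given $h \in P$, join $y$ to $hy$ by a sequence $(w_i)$ as in the definition. Then $h$ is the product of the elements $h_{w_i}\inv h_{w_{i+1}}$.
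\end{proof}

\subsection{A local criterion for finite generation}

Let $\ell$ be a function from $\Omega$ to a well-ordered set. We say that $g \in G$ \emph{reduces $\ell$ at} a cut $x$ if $x$ has a neighbourhood $[u,v]$ such that $\ell(gw) < \ell(w)$ whenever $u < w < v$. This is automatic when $x$ lies between two consecutive points.

\begin{prop}\label{prop: criterion}
Let $\Omega$ be a $G$-chain. Let $t \in G$ and $y \in \Omega$ be such that the sequence $(t^i y)_{i \in \bZ}$ is increasing and unbounded in both directions. Suppose that $\ell$ is $t$-invariant, and that at every cut some element of $G$ reduces $\ell$. Then $\Omega$ is finitely generated.
\end{prop}

\begin{proof}
Call an interval \emph{good} if a single element of $G$ lowers $\ell$ at all of its points other than the endpoints. Subintervals of good intervals are good. We first claim that $[y,ty]$ is a concatenation of finitely many good intervals. If it is not, consider the points $w$ such that $w \leq y$ or $[y,w]$ is such a concatenation. They form the lower set of a cut. If $[u,v]$ is a good neighbourhood of this cut, then $v$ also lies in the lower set, which is absurd.

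Translating by powers of $t$, we obtain an increasing sequence $(u_i)_{i \in \bZ}$ and elements $g_i \in G$ such that $g_i$ lowers $\ell$ strictly between $u_i$ and $u_{i+1}$. For some $r \geq 1$, they satisfy $u_{i+r} = tu_i$ and $g_{i+r} = tg_it\inv$. Define $F(w) = g_i w$ for $u_i < w < u_{i+1}$. Since $F$ lowers $\ell$, the $F$-trajectory of any point ends at some $u_i$ after finitely many steps.

Let $Q$ consist of the points $u_i$, together with the trajectories of the points $g_iu_i$ and $g_iu_{i+1}$. It is a finite union of $\langle t \rangle$-orbits, so it is ordered like $\bZ$. By construction,
$$g_i\big(Q \cap [u_i,u_{i+1}]\big) \subseteq Q.$$
Let $E$ be a set of representatives, modulo $t$, of the pairs of consecutive points of $Q$. Let $\tau(w)$ be the number of steps that $w$ takes to enter $Q$.

We join $w < w'$ by induction on $\tau(w) + \tau(w')$. If the sum is zero, both points lie in $Q$ and we are done. Otherwise, subdivide $[w,w']$ at the points of $Q$ that it contains. No piece has a larger sum, so we may assume that $[w,w'] \subseteq [u_i,u_{i+1}]$ for some $i$. Now $g_i$ keeps an endpoint in $Q$ inside $Q$, and lowers $\tau$ at an endpoint outside $Q$. By induction, $g_iw$ is joined to $g_iw'$. Translating by $g_i\inv$ joins $w$ to $w'$.
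\end{proof}

\begin{ex}[The Klein bottle group]
Order the elements $a^ib^j$ of $\langle a,b \mid bab = a \rangle$ lexicographically, and take $t = a$ and $\ell(a^ib^j) = |j|$. Modulo $t$, the only cut which is not between consecutive points separates $\langle b \rangle$ from $a\langle b \rangle$. The points near it are $b^j$ and $ab^{-j}$ with $j$ large. Left multiplication by $b\inv$ lowers $\ell$ on both sides, so the cone is finitely generated. In $\bZ^2$, no single element does both jobs.
\end{ex}

\subsection{Bending}

\begin{lem}[Bending]\label{lem: bend}
Let $K = \langle B, s \mid s\inv d s = d' \rangle$ be an HNN extension over infinite cyclic subgroups $\langle d \rangle, \langle d' \rangle \leq B$, and let $m \in \bZ$. Let $\rho$ be a free action of $K$ on a chain, such that $\rho(d)$ fixes a cut $x$. Let $\hat d$ be the map equal to the identity below $x$ and to $\rho(d)^m$ above $x$. Then
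$$\rho'|_B = \rho|_B, \qquad \rho'(s) = \hat d \circ \rho(s)$$
defines a free action of $K$ on the same chain.
\end{lem}

We call $\rho'$ the \emph{bending} of $\rho$ at $x$.

\begin{proof}
The map $\hat d$ is an order-preserving bijection which commutes with $\rho(d)$, so the relation is preserved. Let $k \neq 1$ be written as a reduced word of the HNN extension, and let $w$ be a point. Then $\rho'(k)w = \rho(k')w$, where $k'$ is obtained by replacing some letters $s$ by $d^ms$ and some letters $s\inv$ by $s\inv d^{-m}$. A syllable between $s\inv$ and $s$ is only multiplied by powers of $d$, so it stays outside $\langle d \rangle$. A syllable between $s$ and $s\inv$ is unchanged. Thus $k'$ is reduced and has the same stable letters as $k$. By Britton's lemma \cite[Chapter IV.2]{LS}, $k' \neq 1$. Hence $\rho'(k)w \neq w$.
\end{proof}

\section{Background on the manifolds}\label{sec: surface}

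In this section, we define the maps $f_m$ and fix notation in the universal cover of the fibre.

\subsection{Two tori glued along a slit}

Take the torus $\bR^2/\bZ^2$, with coordinates $(\xi,\eta)$, and cut it open along the vertical slit $\{0\} \times [0,\frac12]$. The result is a one-holed torus $S_0$, whose boundary consists of the left and right banks of the slit. Let $S_1$ be a second copy, and glue the left bank of each copy to the right bank of the other. We obtain a closed orientable surface $S$ of genus two. It has a flat metric with two cone points of angle $4\pi$, and directions on it are globally defined. A \emph{saddle connection} is a straight segment with cone points at its ends and none in its interior.

We use two affine homeomorphisms of $S$, both of which fix the cone points.

\begin{itemize}
\item The reflection $R$ is given by $(\xi,\eta) \mapsto (-\xi,\eta)$ and exchanges $S_0$ with $S_1$. It fixes their common boundary pointwise.
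\item Let $\theta = \xi - 2\eta \bmod 1$. Both ends of the slit have $\theta = 0$. Every other level set of $\theta$ in the torus is a closed line in the direction $(2,1)$ which crosses the slit exactly once. So the points of $S$ with $0 < \theta < 1$ form a single cylinder, whose core curve has displacement vector $(4,2)$. The Dehn twist $D$ moves each point of this cylinder by $\theta \cdot (4,2)$ and fixes all other points.
\end{itemize}

\begin{lem}\label{lem: pA}
For $m \geq 1$, the map $f_m = R \circ D^m$ is pseudo-Anosov with stretch factor $4m + \sqrt{16m^2+1}$. Its mapping torus $M_m$ is a closed non-orientable hyperbolic $3$-manifold.
\end{lem}

\begin{proof}
The derivative of $f_m$ is
$$\begin{pmatrix} -1 & 0 \\ 0 & 1 \end{pmatrix}\begin{pmatrix} 1+4m & -8m \\ 2m & 1-4m \end{pmatrix},$$
which has determinant $-1$ and trace $-8m$. An affine map with hyperbolic derivative is pseudo-Anosov \cite{Th88}. The mapping torus of a pseudo-Anosov map is hyperbolic by Thurston's theorem \cite{Th98}.
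\end{proof}

From now on, $m \geq 1$ is fixed.

\subsection{Sheets, walls and strips}

Let $K$ be the deck group of the universal cover $\tilde S$. We call the lifts of $S_0$ and $S_1$ \emph{sheets}, and the lifts of their common boundary \emph{walls}. Walls are geodesics of the flat metric. Sheets and walls are the vertices and edges of a tree, the \emph{dual tree}. The components of the preimage of $\{0 < \xi < 1\}$ are called \emph{strips}. They form two $K$-orbits, one over $S_0$ and one over $S_1$.

Fix a strip $\Sigma$ over $S_0$, and identify its closure with $[0,1] \times \bR$. Let $Y$ be the sheet containing it, and let $o = (\frac12,\frac34)$ and $z = (0,\frac12)$. Let $a, b \in K$ move $o$ along a straight line by one unit to the right and one unit upwards, respectively. The stabiliser of $Y$ is the free group $A = \langle a,b \rangle$, and the stabiliser of $\Sigma$ is $\langle b \rangle$.

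Let $W$ be the wall containing $\{0\} \times [0,\frac12]$. The strips $\Sigma$ and $a\Sigma$ meet along $\{1\} \times [\frac12,1]$, and the two banks of a slit meet at each end of this segment. Hence
\begin{equation}\label{eq: walls}
bW \supset \{0\} \times [1,\tfrac32], \qquad abW \supset \{1\} \times [1,\tfrac32], \qquad b\inv abW = aW \supset \{1\} \times [0,\tfrac12].
\end{equation}
The stabiliser of $W$ in $K$ is generated by $c = a\inv b\inv ab$.

The lifts of $R$ and $D$ which fix the cone point $z$ induce automorphisms $R_*$ and $D_*$ of $K$. The lift of $R$ is the reflection in $W$, and $K = A *_{\langle c \rangle} R_*(A)$. The core curve of the cylinder has non-zero displacement vector, so it is non-separating. Cutting along it gives a splitting
\begin{equation}\label{eq: HNN}
K = \langle B, s \mid s\inv d s = d' \rangle, \qquad D_*|_B = \mathrm{id}, \qquad D_*(s) = ds,
\end{equation}
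where $d$ represents the core curve with a suitable orientation. Put
$$\delta = D_*^m, \qquad \phi = \delta\inv R_*.$$
Since $\phi\inv = R_*\delta$ is induced by $f_m$, we have $\pi_1(M_m) \cong K \rtimes_\phi \bZ$.

Finally, let $\Gamma = K \rtimes \langle \iota \rangle$, where $\iota$ has infinite order and $\iota k \iota\inv = R_*(k)$. The element $T = \iota^2$ is central, and
\begin{equation}\label{eq: Gamma}
\Gamma = \big(A \times \langle T \rangle\big) *_{\langle c, T \rangle} \langle c, \iota \rangle, \qquad \langle c,\iota \rangle \cong \bZ^2.
\end{equation}
In other words, $\Gamma$ is $F_2 \times \bZ$ with a square root of the central generator adjoined, which commutes with $c$. It acts on $\tilde S$, with $\iota$ acting as the reflection in $W$. The stabiliser of $W$ is $\langle c,\iota \rangle$, and any other element has the form
\begin{equation}\label{eq: normal}
\gamma = \iota^j\, h_1\, \iota\, h_2 \cdots \iota\, h_n\, \gamma_0, \qquad n \geq 1, \quad h_i \in A - \langle c \rangle, \quad \gamma_0 \in \langle c,\iota \rangle.
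\end{equation}
The path from $W$ to $\gamma W$ in the dual tree crosses $n$ sheets. The first of these is $\iota^jY$, and the path leaves it through the wall $\iota^jh_1W$.

\section{An action of the surface group on the line}\label{sec: base}

In this section, we construct a $\Gamma$-chain $\Omega$ and prove the three facts about it that are needed later: Lemmas \ref{lem: reduce}, \ref{lem: level} and \ref{lem: cut}.

\subsection{Constructing the action}

Give $S_0$ a hyperbolic metric with geodesic boundary. Then $Y$ becomes a convex subset of $\bH^2$, and $A$ becomes a convex cocompact Fuchsian group. Each wall of $Y$ cuts off an open arc of the circle at infinity, called a \emph{gap}. The complement of the gaps is the limit set, which is a Cantor set.

Lift the action of $A$ from the circle to $\bR$, choosing the lifts of $a$ and $b$ which have fixed points. Let $T$ act as the positive deck transformation. We use the words gap and limit set for their lifts as well. For a suitable orientation, there are lifts of the repelling and attracting points of $a$ and $b$ such that
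$$a^- < b^- < a^+ < b^+ < Ta^-.$$

The horizontal and vertical lines through $o$ divide $Y$ into four quadrants. By \eqref{eq: walls}, the walls $W$, $bW$, $abW$ and $aW$ lie in the lower left, upper left, upper right and lower right quadrants, respectively. So $W$ has a gap $J \subset (a^-,b^-)$. Each of $a$ and $b$ preserves the intervals between its own fixed points, and therefore
\begin{equation}\label{eq: gaps}
\begin{aligned}
aJ &\subset (b^-,a^+), & bJ &\subset (T\inv b^+, a^-), \\
abJ &\subset T\inv(a^+,b^+), & b\inv abJ &\subset T\inv(b^-,a^+).
\end{aligned}
\end{equation}
It follows that $b\inv abJ = T\inv aJ$, that is, $cJ = T\inv J$. Thus the stabiliser of $J$ in $A \times \langle T \rangle$ is generated by $cT$. Write
$$J = (p_0,p_3), \qquad p_4 = Tp_0, \qquad I = [p_3,p_4].$$
Choose $e = (cT)^{\pm 1}$ so that $e$ moves the interior of $I$ downwards.

The gaps form one orbit of $A \times \langle T \rangle$. So we may change the action of $e$ on $J$ and extend the change equivariantly. This does not alter the action on the limit set or the permutation of the gaps. We do it so that $e$ has exactly two fixed points $p_1 < p_2$ in $J$, moving points upwards on $(p_0,p_1)$ and $(p_2,p_3)$, and downwards on $(p_1,p_2)$. Put $p_{i+4} = Tp_i$ for all $i \in \bZ$.

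Two fixed-point-free homeomorphisms of open intervals which move points in the same direction are conjugate by an increasing homeomorphism. Hence there is an increasing homeomorphism $\iota \colon [p_0,p_2] \to [p_2,p_4]$ which commutes with $e$. Extend it to $\bR$ by requiring that $\iota^2 = T$. Then $\iota$ commutes with $e$ and $T$, and $\iota p_i = p_{i+2}$. By \eqref{eq: Gamma}, this defines an action of $\Gamma$ on $\bR$. The line is partitioned into the open intervals $\iota^j(p_0,p_1)$ and the closed intervals $\iota^jI$, and
\begin{equation}\label{eq: pingpong}
\iota\inv I = [p_1,p_2] \subset J.
\end{equation}

Fix $y \in (p_0,p_1)$, and let $\Omega = \Gamma y$ with the order induced from $\bR$.

\begin{lem}\label{lem: free}
The group $\Gamma$ acts freely on $\Omega$, and the successor of $\gamma y$ is $\gamma ey$. If $\gamma$ has the form \eqref{eq: normal}, then $\gamma y \in \iota^jh_1T^iJ \subset \iota^jT^{i'}I$ for some $i, i' \in \bZ$.
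\end{lem}

\begin{proof}
We play ping-pong. If $\gamma_0 = \iota^je^i \in \langle c,\iota \rangle$, then $\gamma_0y$ lies in $\iota^j(p_0,p_1)$, and so in a $T$-translate of $J$. An element of $A - \langle c \rangle$ sends the $T$-translates of $J$ to other gaps, which lie in $T$-translates of $I$. By \eqref{eq: pingpong}, $\iota$ sends $T$-translates of $I$ into $T$-translates of $J$. This proves the last statement. It follows that $\gamma y \in (p_0,p_1)$ only when $\gamma \in \langle e \rangle$. Since $e$ moves $(p_0,p_1)$ upwards, the first statement follows.
\end{proof}

We call $\gamma W$ the \emph{wall of} the point $w = \gamma y$. By the lemma, the points of $\Omega \cap I$ lie in gaps, and their walls lie on the same side of $W$ as $Y$. The points $e^iy$ and $\iota e^iy$ accumulate at the two ends of $J$. So $\Omega$ accumulates at both ends of every gap from the inside, and hence at every point of the limit set from both sides.

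\subsection{Reducing the complexity}

For $w = \gamma y$, we define $\ell(w) = (n(w),\lambda(w))$ as follows.
\begin{itemize}
\item If $\gamma = \iota^je^i$, then $n(w) = 0$ and $\lambda(w) = |i|$.
\item If $\gamma$ has the form \eqref{eq: normal}, then $n(w) = n$, and $\lambda(w)$ is the hyperbolic distance from $o$ to $h_1W$.
\end{itemize}
Thus $n(w)$ is the distance from $W$ to the wall of $w$ in the dual tree. The function $\ell$ is $\iota$-invariant. Only finitely many walls of $Y$ meet any ball, so the values of $\ell$ are well-ordered lexicographically.

\begin{lem}\label{lem: reduce}
At every cut of $\Omega$, some element of $K$ reduces $\ell$.
\end{lem}

\begin{proof}
Let $\zeta \in \bR$ be the supremum of the lower set of the cut. If $\zeta$ lies in some $\iota^j(p_0,p_1)$, then the cut lies between consecutive points, and there is nothing to prove. Otherwise we may assume that $\zeta \in I$, since $\iota$ normalises $K$ and preserves $\ell$. In each of the two cases below, we find an open interval $O \ni \zeta$ and an element of $A$ which lowers $\ell$ on $\Omega \cap O$. This suffices because, by the remarks after Lemma \ref{lem: free}, $O$ contains points on both sides of the cut.

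\begin{description}
\item[Case 1: $\zeta$ lies in a gap $hT^iJ \subset I$.] Let $O$ be this gap. Every point of $\Omega \cap O$ has the form \eqref{eq: normal} with $j$ even and $h_1 \in h\langle c \rangle$. So $h\inv$ lowers $n$ by one.

\item[Case 2: $\zeta$ lies in the limit set.] Let $\bar\zeta$ be its image in the circle. Since $A$ is convex cocompact, there are points $uo$, with $u \in A$, which tend to $\bar\zeta$ within a bounded distance of the ray from $o$ to $\bar\zeta$. If $\zeta$ is an endpoint of a gap $hT^iJ$, we take these elements $u$ in $h\langle c \rangle$. Let $H_u$ be the open half-plane of points closer to $uo$ than to $o$. Fix $u$ so far out that $\bar\zeta$ is interior to the ideal boundary of $H_u$.

Choose $O$ so small that every gap meeting $O$, other than a gap with endpoint $\zeta$, is contained in $I$ and has its wall in $H_u$. Let $w \in \Omega$ lie in such a gap, and let $h_1W$ be the wall of the gap. If $u\inv h_1 \in \langle c \rangle$, then $u\inv$ lowers $n(w)$. Otherwise $u\inv$ preserves $n(w)$, and it lowers $\lambda(w)$ because $h_1W$ is closer to $uo$ than to $o$.

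It remains to treat the gap $hT^iJ$ with endpoint $\zeta$, if there is one. If $h \notin \langle c \rangle$, then $u\inv$ lowers $n$ on it, as in Case 1. If $h \in \langle c \rangle$, then $\zeta$ is $p_3$ or $p_4$. Suppose that $\zeta = p_3$. Then $\bar\zeta$ is the attracting point of $e$, so $u \in e^r\langle T \rangle$ for some $r > 0$. After shrinking $O$, the points of $\Omega \cap O \cap J$ are of the form $\iota e^iy$ with $i \geq r$, and $u\inv$ lowers $\lambda$ from $i$ to $i - r$. The case $\zeta = p_4$ is the same, with $r$ and $i$ negative. \qedhere
\end{description}
\end{proof}

\subsection{Straight lines have bounded displacement}

Let
$$U = (b^-,b^+), \qquad V = (T\inv b^+, b^-).$$
Both intervals are invariant under $b$. We may therefore assign an interval to every strip, equivariantly under $K$, by
$$\mathcal U(k\Sigma) = kU, \qquad \mathcal U(k\iota\Sigma) = k\iota V, \qquad k \in K.$$

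\begin{lem}\label{lem: nested}
Suppose that two strips meet along a vertical saddle connection, with $\Sigma_1$ on the left and $\Sigma_2$ on the right. Then $\mathcal U(\Sigma_2) \subseteq \mathcal U(\Sigma_1)$. Moreover, $U \subset I \subset \iota V$.
\end{lem}

\begin{proof}
We have $J \subset (a^-,b^-) \subset V$ and $b^+ < Ta^- \leq p_4$. Hence $U \subset I$, and $\iota\inv I \subset J \subset V$ by \eqref{eq: pingpong}. This is the last statement.

The surface $S$ has four vertical saddle connections, so there are four pairs $(\Sigma_1,\Sigma_2)$ modulo $K$. Recall that $\iota$ exchanges left and right.
\begin{enumerate}
\item The pair $(\Sigma, a\Sigma)$. The interval $U$ contains $a^+$ and lies in $(a^-,Ta^-)$, so $aU \subseteq U$.
\item The pair $(\iota\Sigma, \iota a\inv\Sigma)$. The interval $V$ contains $a^-$ and lies in $(T\inv a^+,a^+)$, so $a\inv V \subseteq V$.
\item The pair $(\iota\Sigma,\Sigma)$, which meets along $W$. We have just seen that $U \subset \iota V$.
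\item The pair $(\Sigma, a\iota a\inv\Sigma)$, which meets along $aW$ by \eqref{eq: walls}. Since $a\iota a\inv\iota\inv \in K$, we must show that $a\iota a\inv V \subseteq U$. By \eqref{eq: gaps} we have $b^- \leq ap_0$, so $a\inv V$ lies below $p_0$. It lies above $T\inv p_3$, because $V$ does. Thus $a\inv V \subseteq T\inv I$. Then $\iota a\inv V \subseteq \iota\inv I \subset J$, and $aJ \subset U$ by \eqref{eq: gaps}. \qedhere
\end{enumerate}
\end{proof}

\begin{defn}[Height and level words]
The \emph{height} $\hgt(w)$ of $w \in \Omega$ is the integer $j$ such that $\iota^jy \leq w < \iota^{j+1}y$. The \emph{displacement} of $\gamma \in \Gamma$ is
$$\|\gamma\| = \sup_{w \in \Omega} |\hgt(\gamma w) - \hgt(w)|.$$
A word $k_1 \cdots k_l$ is \emph{$C$-level} if $\|k_i \cdots k_j\| \leq C$ for all $i \leq j$.
\end{defn}

Displacement is subadditive and invariant under inversion. Since $\gamma$ commutes with $T$, its displacement is finite. For the same reason, if $\gamma$ maps some point of a bounded interval of $\bR$ into that interval, then $\|\gamma\|$ is bounded in terms of the interval alone.

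\begin{lem}\label{lem: level}
Let $X$ be a finite symmetric generating set of $K$, and let $X' \subset K$ be finite. Let $\cK$ be the union of the images of $X'$ under the automorphisms in $\langle R_*, D_* \rangle$. Then there is a constant $C$ such that every element of $\cK$ is represented by a $C$-level word over $X$.
\end{lem}

\begin{proof}
For $k \in X'$, the flat geodesic from $z$ to $kz$ is a concatenation of saddle connections. Let $r$ be the largest number of them that occurs. The lifts of $R$ and $D$ which fix $z$ are affine, so they map saddle connections to saddle connections. Hence, for every $k \in \cK$, there is a path from $z$ to $kz$ made of at most $r$ saddle connections.

Fix a compact set $\Delta \ni z$ with $K\Delta = \tilde S$. Choose points $z = q_0, \dots, q_l = kz$ in order along the path, including the ends of its saddle connections, with consecutive points at distance at most $1$. Choose $g_i \in K$ with $q_i \in g_i\Delta$, and with $g_0 = 1$ and $g_l = k$. The elements $g_{i-1}\inv g_i$ belong to a finite set which does not depend on $k$. Spelling each of them by a fixed word over $X$ gives a word for $k$. By subadditivity, it is enough to bound $\|g_i\inv g_j\|$ uniformly when $q_i$ and $q_j$ lie on the same saddle connection.

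A vertical saddle connection has length $\frac12$, so in that case $g_i\inv g_j$ belongs to a fixed finite set. Any other saddle connection, traversed from left to right, passes through a sequence of strips as in Lemma \ref{lem: nested}. So, after exchanging $i$ and $j$ if necessary, there are strips with $q_i \in \overline{\Sigma_1}$, $q_j \in \overline{\Sigma_2}$ and $\mathcal U(\Sigma_2) \subseteq \mathcal U(\Sigma_1)$. By equivariance,
$$g_i\inv g_j \; \mathcal U(g_j\inv\Sigma_2) \subseteq \mathcal U(g_i\inv\Sigma_1).$$
The strips $g_i\inv\Sigma_1$ and $g_j\inv\Sigma_2$ are among the finitely many whose closures meet $\Delta$. Their intervals therefore lie in a fixed bounded interval, and this bounds $\|g_i\inv g_j\|$.
\end{proof}

\subsection{A cut fixed by the core curve}

The element $d$ of \eqref{eq: HNN} translates a straight line $L \subset \tilde S$ in the direction $(2,1)$ which contains no cone point. Let $d_+$ be whichever of $d^{\pm 1}$ moves $L$ to the right.

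\begin{lem}\label{lem: cut}
There is a cut $x_0$ of $\Omega$, fixed by $d$, with the following property. For every $\gamma \in \Gamma$ and all sufficiently large $j$, we have $n(d_+^{-j}w) < n(\gamma w)$ for all $w$ near $x_0$.
\end{lem}

\begin{proof}
The line $L$ passes alternately through sheets over $S_0$ and sheets over $S_1$. So for some $k \in K$, it crosses the wall $kW$ from $k\iota\Sigma$ into $k\Sigma$. Being a geodesic, it crosses no wall twice. Hence $d_+$ is a hyperbolic isometry of the dual tree, of translation length $\tau > 0$ say. The walls $W_r = d_+^rkW$ lie along its axis, and $d_+^rkY$ is the sheet on the forward side of $W_r$.

The strip $d_+k\iota\Sigma$ comes after $k\Sigma$ along $L$, so Lemma \ref{lem: nested} gives
$$d_+kI \subset \mathcal U(d_+k\iota\Sigma) \subseteq \mathcal U(k\Sigma) \subset kI.$$
Thus the intervals $I_r = d_+^rkI$ are nested. The walls of the points of $\Omega \cap I_r$ lie beyond $W_r$, so no point of $\Omega$ lies in every $I_r$. Define $x_0$ by declaring that $w < x_0$ if and only if $w$ lies below some $I_r$. This cut is fixed by $d_+$.

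We have $\iota y \in (p_2,p_3)$ and $Ty \in (p_4,p_5)$. So $d_+^rk[\iota y,Ty]$ is a neighbourhood of $x_0$, and the wall of any point $w$ in it is $W_r$ or lies beyond $W_r$. Given $\gamma$ and $j$, take $r$ so large that $\gamma\inv W$ and $d_+^jW$ both lie behind $W_r$. Then
$$n(d_+^{-j}w) - n(\gamma w) = \dist(d_+^jW, W_r) - \dist(\gamma\inv W, W_r).$$
For $r \geq j$, the right-hand side is at most $-j\tau$ plus a constant depending only on $\gamma$ and $k$.
\end{proof}

\section{Bending at infinitely many heights}\label{sec: bend}

In this section, we turn the action of $\Gamma$ into an action of $\pi_1(M_m)$ on the same chain. We continue to write the original action by juxtaposition.

\subsection{A single bending}

Let $\beta$ be the bending at $x_0$ of the original action of $K$, with respect to the splitting \eqref{eq: HNN}. So $\beta(k) = k$ for $k \in B$, and $\beta(s) = \hat d \circ s$, where $\hat d$ is the identity below $x_0$ and $d^m$ above it.

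Say that an order-preserving bijection of $\Omega$ is \emph{piecewise in} a set $F$ of maps if finitely many cuts from $Kx_0$ divide $\Omega$ into pieces, on each of which it agrees with an element of $F$. The bijections which are piecewise in $K$ form a group that preserves $Kx_0$. This group contains $\hat d$, so it contains $\beta(K)$. Conversely, $\hat d$ is piecewise in $\beta(K)$ and $s = \hat d\inv \circ \beta(s)$. So every element of $K$ is piecewise in $\beta(K)$.

Fix a finite symmetric generating set $X$ of $K$ which consists of $s^{\pm 1}$ and elements of $B$, and which contains $d$. Choose a finite set $X' \supseteq X$ such that
\begin{equation}\label{eq: Xprime}
\text{every element of } X \cup R_*(X) \text{ is piecewise in } \beta(X').
\end{equation}
Let $\cK$ be as in Lemma \ref{lem: level}. It is invariant under $\delta$ and $\phi$.

For any fixed $k \in K$, the map $\beta(k)$ agrees with $k$ at all sufficiently low points, and with $\delta(k)$ at all sufficiently high points. Indeed, this is true for $k \in X$, and it passes to products. We can therefore fix an integer $C \geq 1$ with the following properties.
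\begin{enumerate}
\item[(C1)] Every element of $\cK$ is represented by a $C$-level word over $X$.
\item[(C2)] Points of height $\leq -C$ are below $x_0$, and points of height $\geq C$ are above $x_0$.
\item[(C3)] For $k \in X$, we have $\beta(k)w = kw$ if $\hgt(w) \leq -C$, and $\beta(\delta\inv(k))w = kw$ if $\hgt(w) \geq C$.
\end{enumerate}

The next lemma says that the bending affects the infinite set $\cK$ only in a bounded window.

\begin{lem}\label{lem: window}
For all $k \in \cK$,
$$\beta(k)w = \begin{cases} kw & \hgt(w) \leq -2C, \\ \delta(k)w & \hgt(w) \geq 2C. \end{cases}$$
\end{lem}

\begin{proof}
Let $\hgt(w) \leq -2C$, and let $k_1 \cdots k_l$ be a $C$-level word for $k$. All the points $k_{i+1} \cdots k_lw$ have height $\leq -C$, so (C3) applies to one letter after another. Now let $\hgt(w) \geq 2C$, and let $k_1 \cdots k_l$ be a $C$-level word for $\delta(k)$. Then $\beta(k)$ is the product of the maps $\beta(\delta\inv(k_i))$. All the points $k_{i+1} \cdots k_lw$ have height $\geq C$, so (C3) applies again.
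\end{proof}

\subsection{Passing to the limit}

Fix an \textbf{odd} integer $N > 6C$, and let $t = \iota^N$. Then $t$ raises heights by $N$, and $tkt\inv = R_*(k)$ for $k \in K$. For $j \in \bZ$, define actions of $K$ by
$$\alpha_j(k) = t^j\,\phi^{-j}(k)\,t^{-j}, \qquad \beta_j(k) = t^j\,\beta(\phi^{-j}(k))\,t^{-j}.$$
Since $R_*\phi\inv = \delta$, we have $\alpha_{j+1}(k) = t^j\,\delta(\phi^{-j}(k))\,t^{-j}$. So Lemma \ref{lem: window} gives, for all $k \in \cK$,
\begin{equation}\label{eq: transition}
\beta_j(k)w = \begin{cases} \alpha_j(k)w & \hgt(w) \leq jN - 2C, \\ \alpha_{j+1}(k)w & \hgt(w) \geq jN + 2C. \end{cases}
\end{equation}

Let \emph{band $j$} be the set of points with $|\hgt(w) - jN| \leq N - 2C$. Every cut has a neighbourhood contained in one band. For integers $p \leq q$ and $k \in \cK$, define
$$\rho_{p,q}(k)w = \begin{cases} \alpha_p(k)w & \hgt(w) \leq pN - 2C, \\ \beta_j(k)w & w \text{ in band } j, \quad p \leq j < q, \\ \alpha_q(k)w & \hgt(w) \geq (q-1)N + 2C. \end{cases}$$
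These ranges cover $\Omega$, and the formulas agree on the overlaps by \eqref{eq: transition}. Directly from the definitions,
\begin{equation}\label{eq: shift}
t\,\rho_{p,q}(k)\,t\inv = \rho_{p+1,q+1}(\phi(k)).
\end{equation}

\begin{lem}\label{lem: finite}
Each $\rho_{p,q}$ is the restriction to $\cK$ of a free order-preserving action of $K$ on $\Omega$.
\end{lem}

\begin{proof}
We use induction on $q - p$. The action $\rho_{p,p} = \alpha_p$ is free. For the step from $q$ to $q+1$, we may assume that $q = 0$ by \eqref{eq: shift}. So let $\rho$ be a free action extending $\rho_{p,0}$. For $k \in \cK$, we have $\rho(k) = k$ at heights $\geq -N + 2C$. By (C2), $\rho(d)$ fixes $x_0$ and agrees with $d$ above $x_0$.

Let $\rho'$ be the bending of $\rho$ at $x_0$, which is free by Lemma \ref{lem: bend}. Thus $\rho'(s) = \hat d \circ \rho(s)$, with the same map $\hat d$ as before. Using (C2) and $\|s\| \leq C$, we see that for every letter $k \in X$,
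\begin{equation}\label{eq: letters}
\rho'(k) = \rho(k) \text{ at heights} \leq -2C, \qquad \rho'(k) = \beta(k) \text{ at heights} \geq -N + 2C.
\end{equation}
In particular, $\rho'(k) = k$ at all heights between $-4C$ and $-2C$.

Now let $k \in \cK$, and let $k_1 \cdots k_l$ be a $C$-level word for it. Fix a point $w_0$ of height $-3C$. As the letters are applied to $w_0$ one at a time by $\rho'$, the point follows its trajectory under the original action, and its height stays between $-4C$ and $-2C$. This trajectory is a barrier for all other points.
\begin{itemize}
\item If $w \leq w_0$, then the trajectory of $w$ stays at heights $\leq -2C$. So $\rho'(k)w = \rho(k)w$ by \eqref{eq: letters}.
\item If $w \geq w_0$, then the trajectory of $w$ stays at heights $\geq -4C$. So $\rho'(k)w = \beta(k)w$ by \eqref{eq: letters}.
\end{itemize}
In both cases, $\rho'(k)w = \rho_{p,1}(k)w$ by \eqref{eq: transition}.
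\end{proof}

\begin{prop}\label{prop: limit}
There is a free order-preserving action $\rho$ of $K$ on $\Omega$ such that
\begin{enumerate}
\item $\rho(k) = \beta_j(k)$ on band $j$, for all $k \in \cK$ and $j \in \bZ$,
\item $t\rho(k)t\inv = \rho(\phi(k))$ for all $k \in K$.
\end{enumerate}
\end{prop}

\begin{proof}
For $k \in X$ and $w \in \Omega$, the point $\rho_{-q,q}(k)w$ is constant for all large $q$. The same then holds for every $k \in K$, by induction on word length. Let $\rho(k)w$ be the eventual value. Each $\rho_{-q,q}$ is a free order-preserving action, so $\rho$ is one too. Statement 1 holds by definition. Statement 2 follows from it for $k \in X$, because $t\beta_j(k)t\inv = \beta_{j+1}(\phi(k))$, and $X$ generates $K$.
\end{proof}

We have obtained an action on $\Omega$ of
$$G = K \rtimes_\phi \langle t \rangle \cong \pi_1(M_m),$$
in which $K$ acts by $\rho$ and $t$ acts by $\iota^N$.

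\subsection{Finite generation}\label{sec: fg}

We now compare $G$ with the subgroup $\Gamma_N = \langle K,\iota^N \rangle$ of $\Gamma$, which acts in the original way. Let $\cZ = \Gamma_Nx_0$.

\begin{defn}[Locally in]
An order-preserving bijection of $\Omega$ is \emph{locally in} a group $F$ of such bijections if it has the following two properties.
\begin{itemize}
\item Near each cut outside $\cZ$, it agrees with an element of $F$.
\item At each cut $x \in \cZ$, it agrees with one element of $F$ just below $x$ and with one element of $F$ just above $x$.
\end{itemize}
\end{defn}

\begin{lem}\label{lem: local}
Every element of $\rho(K)$ is locally in $K$. Every element of $G$ is locally in $\Gamma_N$, and every element of $\Gamma_N$ is locally in $G$.
\end{lem}

\begin{proof}
Let $k \in X$. On band $j$, the map $\rho(k)$ equals $t^j\beta(\phi^{-j}(k))t^{-j}$. The map $\beta(\phi^{-j}(k))$ is piecewise in $K$, the element $t$ normalises $K$, and $t^jKx_0 \subseteq \cZ$. Hence $\rho(k)$ is locally in $K$. In particular, $G$ preserves $\cZ$.

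Conversely, write $k = t^jk't^{-j}$ with $k' \in X \cup R_*(X)$. By \eqref{eq: Xprime}, finitely many cuts of $\cZ$ divide $\Omega$ into pieces on each of which $k$ agrees with an element of
$$t^j\beta(X')t^{-j} = \beta_j(\phi^j(X')).$$
Since $\phi^j(X') \subseteq \cK$, these maps agree with elements of $\rho(K)$ on band $j$. So $k$ is locally in $G$.

The map $t$ belongs to both groups. Among bijections which preserve $\cZ$, the property of being locally in $F$ is closed under composition. So all three statements follow from the case of generators.
\end{proof}

\begin{lem}\label{lem: orbits}
The group $G$ acts freely on $\Omega$. It has $N$ orbits, and any $N$ consecutive points of $\Omega$ meet every orbit.
\end{lem}

\begin{proof}
Let $\chi \colon \Gamma \to \bZ$ be the exponent sum of $\iota$, and put $\chi(\gamma y) = \chi(\gamma)$. By Lemma \ref{lem: local}, $\rho(K)$ preserves $\chi$, while $t$ adds $N$ to it. So the stabiliser of a point lies in $K$, and it is trivial by Proposition \ref{prop: limit}.

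By Lemma \ref{lem: local}, $G$ and $\Gamma_N$ have the same orbits, namely the level sets of $\chi$ modulo $N$. By Lemma \ref{lem: free}, passing to the successor adds $\chi(e) = \pm 2$ to $\chi$. Since $N$ is odd, $N$ consecutive points realise every residue.
\end{proof}

\begin{prop}\label{prop: fg}
The $G$-chain $\Omega$ is finitely generated.
\end{prop}

\begin{proof}
We apply Proposition \ref{prop: criterion} with the function $\ell$, which is $t$-invariant. Let $x$ be a cut.

\begin{description}
\item[Case 1: $x \notin \cZ$.] By Lemma \ref{lem: reduce}, some $k \in K$ reduces $\ell$ at $x$ in the original action. By Lemma \ref{lem: local}, $k$ agrees near $x$ with an element of $G$.

\item[Case 2: $x \in \cZ$.] Choose $\gamma \in \Gamma_N$ with $\gamma x = x_0$. Some $g \in G$ agrees with $\gamma$ just below $x$, so $gx = x_0$. In turn, $g$ agrees with elements $\gamma_-, \gamma_+ \in \Gamma_N$ just below and just above $x$, respectively. Both of these map $x$ to $x_0$.

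On band $0$, we have $\rho(d) = \beta(d) = d$. Since $d$ fixes $x_0$, each $\rho(d_+^{-j})$ agrees with $d_+^{-j}$ near $x_0$. Choose $j$ so large that Lemma \ref{lem: cut} applies to both $\gamma_-\inv$ and $\gamma_+\inv$. For $w$ near $x$, put $w' = \gamma_\pm w$, with the sign determined by the side of $x$ on which $w$ lies. Then $w'$ is near $x_0$, and
$$n\big(\rho(d_+^{-j})\,g\,w\big) = n(d_+^{-j}w') < n(\gamma_\pm\inv w') = n(w).$$
So the single element $\rho(d_+^{-j})g$ of $G$ reduces $\ell$ at $x$. \qedhere
\end{description}
\end{proof}

\begin{thm}\label{thm: cone}
For every odd $N > 6C$, the set
$$P_N = \{g \in G \mid gy > y\}$$
is a finitely generated positive cone of $\pi_1(M_m)$.
\end{thm}

\begin{proof}
The action is free by Lemma \ref{lem: orbits} and finitely generated by Proposition \ref{prop: fg}. By Lemma \ref{lem: orbits}, every point of $\Omega$ reaches $Gy$ after fewer than $N$ successor steps. So Lemma \ref{lem: round} applies with $H = G$.
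\end{proof}

\section{Applications}\label{sec: applications}

In this section, we deduce the results stated in the overview.

\subsection{Infinitely many cones}\label{sec: many}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The abstract group $G = K \rtimes_\phi \langle t \rangle$ does not depend on $N$. For a positive cone $P$ of $G$, with left-order $\prec$, define
$$\nu(P) = \inf\{\,|k|_X \mid k \in K, \text{ and } kg \succ tg \text{ for some } g \in G\,\}.$$
Conjugating $P$ changes the order by a right translation, so it does not change $\nu(P)$.

By Lemma \ref{lem: local}, $\rho(K)y$ is the set of points with $\chi = 0$. It is unbounded, because it contains the points $c^iy$ and $cJ = T\inv J$. Hence $\nu(P_N)$ is finite.

By Lemma \ref{lem: window} and (C1), each $\beta(k)$ with $k \in \cK$ changes heights by at most $C$ at all points $w$ with $|\hgt(w)| \geq 2C$. By monotonicity, it changes heights by at most $5C$ everywhere. The same bound holds for $\rho(k)$ with $k \in X$, by Proposition \ref{prop: limit}. Since $t$ raises heights by $N$, we get $\nu(P_N) \geq N/5C$.

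So the cones $P_N$ fall into infinitely many conjugacy classes. By Mostow rigidity, $\mathrm{Out}(G)$ is finite. Hence they fall into infinitely many orbits of $\mathrm{Aut}(G)$.
\end{proof}

\subsection{Application to finite index subgroups}\label{sec: covers}

\begin{proof}[Proof of Theorem \ref{thm: genus}]
Let $r = g - 1$, which is odd, and fix an odd $N > 6C$. By Lemma \ref{lem: orbits}, there is $\mu \in G$ such that $\mu y$ lies $N$ successor steps above $y$. Since $\chi(\mu y) = \pm 2N$, the exponent sum of $t$ in $\mu$ is $\pm 2$.

The homomorphisms $K \to \bZ$ which are invariant under $R_*$ form a group of rank two, since their values on $a$ and $b$ are arbitrary. So there is a surjective one which vanishes on $d$. By \eqref{eq: HNN}, it is also invariant under $D_*$, and hence under $\phi$. Reduce it modulo $r$, and extend it to $\psi \colon G \to \bZ/r\bZ$. The value $\psi(t)$ is arbitrary and $2$ is invertible modulo $r$, so we can arrange that $\psi(\mu) = 1$.

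Let $H = \ker\psi$. For every $h \in G$, there is $0 \leq i < r$ with $h\mu^i \in H$, and $h\mu^iy$ lies $iN$ successor steps above $hy$. So every point of $\Omega$ reaches $Hy$ after finitely many successor steps. By Lemma \ref{lem: round}, $H$ has a finitely generated positive cone.

Since $\psi|_K$ is onto, the cover of $M_m$ corresponding to $H$ fibres over the circle, with fibre a connected $r$-fold cover of $S$. This fibre has genus $r + 1 = g$. The monodromy is a lift of $f_m$, so it has the stretch factor given in Lemma \ref{lem: pA}.

It remains to see that infinitely many manifolds occur as $m$ varies. A closed orientable hyperbolic $3$-manifold has, up to isotopy, only finitely many fibrations with fibre of a given genus \cite{Th86}. We apply this to the orientation covers, which are the mapping tori of the squares of the monodromies. The stretch factors are distinct for distinct $m$, so each homeomorphism type occurs for only finitely many $m$.
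\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: regular}]
A finitely generated positive cone is regular. By a theorem of Su \cite[Theorem 1.1]{Su20}, every finite index subgroup of a finitely generated group with a regular positive cone also has a regular positive cone. The mapping torus of $f_m^2$ is an orientable double cover of $M_m$.
\end{proof}

\section{Conclusions}

Closed hyperbolic $3$-manifold groups can have left-orders which are specified by finitely many positive generators. The obstructions in \cite{Cal, Su20} therefore concern the geometry of the words that spell a cone, and do not prevent the cone itself from being simple.

Non-orientability enters the construction through the parity of $N$. The successor map changes $\chi$ by $2$, so it runs through all the orbits only when $t$ is an odd power of $\iota$. In that case, the monodromy reverses orientation. In the orientation cover, the successor map has two cycles of orbits, and Lemma \ref{lem: round} does not apply. This resembles the parity condition for $F_n \times \bZ$ in \cite{MMRT, Su26}, but we have not proved that it is an obstruction.

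\begin{openq}
Can the fundamental group of a closed orientable hyperbolic $3$-manifold have a finitely generated positive cone?
\end{openq}

\end{document}
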